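# Non-uniqueness at the uniqueness threshold for percolation on hyperbolic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Bernoulli bond percolation has infinitely many infinite clusters at the uniqueness threshold $p_u$ on every quasi-transitive graph quasi-isometric to $\mathbb H^d$, $d\ge3$. The same holds for all Cayley graphs of hyperbolic groups whose boundary is connected and has no cut pair, and of non-elementary torsion-free hyperbolic groups with vanishing first $\ell^2$-Betti number. We deduce that a positive first $\ell^2$-Betti number does not imply uniqueness at $p_u$. The proof adapts Gouëzel's barrier method from random walks to percolation.

## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, locally finite, quasi-transitive graph. Under $\mathbb P_p$, edges are open independently with probability $p$. Write $\tau_p(u,v)=\mathbb P_p(u\leftrightarrow v)$. The number of infinite clusters is almost surely a constant in $\{0,1,\infty\}$ [NS]. Let $p_c$ and $p_u$ be the infima of the parameters for which this number is nonzero and equal to one, respectively. The question of what happens at $p_u$ itself goes back to Benjamini and Schramm [BS96].

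### Previous results

Uniqueness holds at $p_u$ for nonamenable one-ended planar transitive graphs [BS01], such as regular tessellations of $\mathbb H^2$. It also holds trivially when $p_u=1$. It fails for:

- nonamenable products (Schonmann [Sc], Peres [P]);
- Kazhdan groups (Lyons–Schramm [LS]), with extensions of these two cases by Gaboriau and Tucker-Drob [GT];
- groups with an amenable wq-normal subgroup of exponential growth (Hutchcroft–Pan [HP]).

Hutchcroft [H] proved $p_c<p_u$ for nonamenable hyperbolic graphs, and the recent preprint [O] treats all nonamenable quasi-transitive graphs. This inequality does not determine the behaviour at $p_u$.

None of the criteria above applies to a cocompact lattice in $\mathbb H^d$ with $d\geq3$. To my knowledge, the answer was not known for any such lattice.

Hutchcroft and Pan also observe that, in the examples analysed so far, uniqueness at $p_u$ coincides with positivity of the first $\ell^2$-Betti number $\beta_1^{(2)}$. They note that no implication had been proved in either direction.

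### New results

Call a compact metric space **$k$-inseparable** if it is locally connected, has more than one point, and the complement of every set of at most $k$ points is connected.

**Theorem A.** *Let $G$ be a connected, locally finite, quasi-transitive, Gromov hyperbolic graph with $2$-inseparable boundary. Then bond percolation at $p_u$ has infinitely many infinite clusters almost surely.*

Spheres of dimension at least two, the Sierpiński carpet and the Menger curve are $2$-inseparable. So Theorem A covers all quasi-transitive graphs quasi-isometric to $\mathbb H^d$, $d\ge3$. It also covers all Cayley graphs of fundamental groups of closed negatively curved manifolds of dimension at least three. By [BS01], "$2$-inseparable" cannot be weakened to "$1$-inseparable".

**Theorem B.**

1. *If $\Gamma$ is a non-elementary torsion-free hyperbolic group with $\beta_1^{(2)}(\Gamma)=0$, then every Cayley graph of $\Gamma$ has infinitely many infinite clusters at $p_u$.*
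2. *The converse is false. There is a torsion-free hyperbolic group with $\beta_1^{(2)}>0$ all of whose Cayley graphs have infinitely many infinite clusters at $p_u$.*

The formal conjecture in [HP] concerns percolation on all overgroups of $\Gamma$, and we do not decide it.

Both theorems follow from the next statement.

**Proposition C.** *Let $G$ be a connected, locally finite, quasi-transitive, hyperbolic graph with $1$-inseparable boundary, and let $o\in V$. Let $H\le\operatorname{Aut}(G)$ have a quasiconvex orbit $Ho$ with $2$-inseparable limit set $Y$. If there is a unique infinite cluster at $p$, then there is $q<p$ with*
$$\inf_{g\in H}\tau_q(o,go)>0.$$

### Method

The key idea comes from Gouëzel [G15], who builds on [GL, G14]. A trajectory that avoids a large ball must cross exponentially many barriers. If each barrier costs a constant factor, such trajectories have superexponentially small weight. This "pre-Ancona inequality" beats every exponential count, and an induction over scales then localizes trajectories.

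Section 3 proves a pre-Ancona inequality for clusters. For random walks, the costs of barriers multiply by the Markov property. We use the following inequality instead. It was conjectured by Kozma and Nitzan [KN] and proved in 2026, first by an AI-generated proof formalized in Lean. Written proofs are in the preprints [BR, Theorem 1] and [Gr].

**Gluing inequality.** *Consider independent bond percolation on a finite graph with arbitrary edge probabilities in $[0,1]$. For a vertex $w$ and vertex sets $A\neq\emptyset$ and $T$,*
$$\mathbb P(w\leftrightarrow A,\ w\leftrightarrow T)\ge \mathbb P(w\leftrightarrow A)\min_{v\in A}\mathbb P(v\leftrightarrow T).$$

By exhaustion, on any countable graph with $A$ finite and $\eta\in[0,1]$,
$$\mathbb P(v\leftrightarrow T)\ge\eta\ \text{ for all }v\in A\quad\Longrightarrow\quad \mathbb P(w\leftrightarrow A,\ w\not\leftrightarrow T)\le1-\eta. \tag{1}$$

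Section 4 shows that global uniqueness implies uniqueness in any neighbourhood of a boundary continuum. Sections 5 and 6 turn this into a finite-size criterion.

Besides Harris's inequality and the results already quoted, we use one more fact for Theorem A:
$$\inf_{u,v}\tau_q(u,v)>0\quad\Longrightarrow\quad q\ge p_u. \tag{2}$$
This is due to [LS] in the unimodular case and to [T] in general.

## 2. Geometry

Until the end of Section 6, $G,H,Y,p$ are as in Proposition C, and $\mathbb P=\mathbb P_p$. "Connected in $S$" means joined by an open path with all vertices in $S$. A set is $s$-separated if its pairwise distances are at least $s$. A continuum is a compact connected set.

Let $d_G$ be the graph distance, $|v|=d_G(o,v)$, and $B(v,r)$ the closed graph ball. Let $Z=\partial G$ and $\bar V=V\cup Z$. Extend the Gromov product $(x|y)_w$ to $\bar V$ as the supremum of lower limits along approximating sequences, and omit $w$ when $w=o$. Hyperbolicity gives
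$$(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-O(1).$$

For $a\in[1/2,1)$ close enough to $1$, the standard chain construction [BuS, Chapter 2] gives a metric $d$ making $\bar V$ compact, with
$$\tfrac14a^{(x|y)}\le d(x,y)\le a^{(x|y)}\qquad(x\ne y).$$
Write $D(x,s)$ for the open $d$-ball. Call $h(v)=a^{|v|}$ the **height** of $v$. We use three facts.

**(G1)** If $v\in V$ and $x\neq v$, then $d(v,x)\ge h(v)/4$. If $d_G(v,w)\le k$, then $d(v,w)\le a^{-k}h(v)$. These follow from $(v|x)\le|v|$ and $(v|w)\ge|v|-k$. In particular, an edge at $v$ has $d$-length at most $2h(v)$. For $z\in Z$, the function $d(z,\cdot)$ changes by a factor at most $9$ along an edge.

**(G2)** Let $0<\beta\le1$. If $d(v,w)\le s$ and $h(v),h(w)\ge\beta s$, then $a^{-d_G(v,w)}\le16\beta^{-2}$. This follows from $d_G(v,w)=|v|+|w|-2(v|w)$. Since degrees are bounded, there are $C,Q\ge1$ such that a set of diameter at most $s$ contains at most $C\beta^{-Q}$ vertices of height at least $\beta s$.

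**(G3)** For each $z\in Z$, fix a geodesic ray from $o$ to $z$. For $0<s\le1$, let $x(z,s)$ be its first vertex of height at most $s$. This vertex has height greater than $s/2$, and $d(z,x(z,s))\le s$. Applying (G2) to the vertices $x(z,\beta s/3)$ and increasing $C$, we see that a $\beta s$-separated subset of $Z$ of diameter at most $s$ has at most $C\beta^{-Q}$ points.

For groups, the next lemma is due to Bonk–Kleiner [BK] and Mackay [M].

**Lemma 1.** *There is $\Lambda\ge2$ with the following properties.*

*(a) Any distinct $y,y'\in Z$ lie in a continuum contained in $Z\cap D(y,\Lambda d(y,y'))$.*

*(b) For $z\in Y$ and $s>0$, any two points of $Y\cap\{s\le d(z,\cdot)\le2s\}$ lie in a continuum contained in $Y\cap\{s/\Lambda\le d(z,\cdot)\le\Lambda s\}$.*

*Proof.* For $x=x(z,s)$ and $y\in Z\setminus\{z\}$, we have
$$(y|z)_x-(y|o)_x=(y|z)-|x|+O(1),\qquad \min\{(y|z)_x,(y|o)_x\}=O(1).$$
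The first relation is the limit of an identity for vertices. The second is hyperbolicity. Thus an upper bound on $(y|o)_x$ is equivalent to an upper bound on $d(y,z)/s$. Likewise, an upper bound on $(y|z)_x$ is equivalent to a positive lower bound on $d(y,z)/s$.

Suppose that $z_n,s_n,y_n,y_n'$ violate (b) with $\Lambda=n$, and put $x_n=x(z_n,s_n)$. By quasiconvexity, there are $g_n\in H$ with $|g_nx_n|$ bounded. Pass to a subsequence along which $g_no,g_nz_n,g_ny_n,g_ny_n'$ converge in $\bar V$ to $o_*,z_*,y_*,y_*'$. The first paragraph gives $y_*,y_*'\notin\{o_*,z_*\}$.

The space $Y\setminus\{o_*,z_*\}$ is connected, locally connected and locally compact. It therefore contains a continuum $J$ that is a neighbourhood in $Y$ of both $y_*$ and $y_*'$. For large $n$, the continuum $g_n^{-1}J$ contains $y_n$ and $y_n'$. On it, $(\cdot|o)_{x_n}$ and $(\cdot|z_n)_{x_n}$ are bounded independently of $n$. This contradicts the choice of the sequence.

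For (a), use the same argument with $\operatorname{Aut}(G)$ and $Z$ in place of $H$ and $Y$. Take $z_n=y_n$ and $s_n=d(y_n,y_n')$, and remove only $o_*$. ∎

## 3. A pre-Ancona inequality for clusters

**Proposition 2.** *There is $c>0$ such that, for all $w\in V$, $\ell>0$ and $0<t\le1$,*
$$\mathbb P\big(w\leftrightarrow V\setminus D(w,\ell),\ \text{but }w\not\leftrightarrow\{h\ge t\}\text{ in }D(w,\ell)\big)\le2e^{-c\ell/t}.$$

The ratio $\ell/t$ is, up to a constant, the number of barriers. It is exponential in the number of levels between heights $\ell$ and $t$, so the bound is doubly exponential, as in [G15].

*Proof.* **Constants.** Let $\theta=\min_v\mathbb P(v\leftrightarrow\infty)>0$ and $\eta=\theta^2/2$. Uniqueness and Harris's inequality give $\tau_p\ge2\eta$. Choose $k$ so that $\lambda=a^{-k}$ satisfies
$$(1-\eta/2)^{\lfloor\lambda/3\rfloor}\le\eta/2. \tag{3}$$
By quasi-transitivity, there is $R\ge k$ such that
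$$\mathbb P(v\leftrightarrow v'\text{ in }B(v,R))\ge\eta\qquad\text{whenever }d_G(v,v')\le k. \tag{4}$$
Put $M=\lambda(a^{-R}+2)$ and $h_j=\lambda^{-j}$.

**Events.** Let $V_s=V\cap D(w,s)$, and let $\mathcal F_s$ be generated by the edges with both ends in $V_s$. For $s>0$, let $K_s$ be the cluster of $w$ in $V_s$. Put
$$f(v)=d(w,v)+2h(v).$$
By (G1), $f(v)\ge s$ whenever $v$ or one of its neighbours lies outside $V_s$.

Fix an integer $N\geq0$. Let $\mathcal R_s$ be the event that $w$ is connected in $V_s\cap\{h\ge h_N\}$ to $\{f\ge s\}$. Stopping a path just before its first exit shows that $\mathcal R_s$ decreases with $s>0$. For $0\le s<s'$, define
$$T(s,j)=\{f\ge s,\ h\ge h_j\},\qquad E(s,s',j)=\mathcal R_{s'}\cap\{K_{s'}\cap T(s,j)=\emptyset\}.$$
The event $E(s,s',j)$ belongs to $\mathcal F_{s'}$ and decreases with $s'$. We claim that
$$\mathbb P\big(E(s,s+Mh_j,j)\mid\mathcal F_s\big)\le\eta/2\qquad(s\ge0,\ 0\le j\le N). \tag{5}$$

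**Downward induction on $j$.** For $j=N$, the event is empty. Assume (5) for $j+1$. Put $b=Mh_{j+1}=(a^{-R}+2)h_j$. Fix $u\ge s$ and consider the finite barrier
$$A=T(u+b,j+1)\cap V_{u+2b}.$$

We show that, given $\mathcal F_u$, each $v\in A$ is connected to $T(s,j)$ in $V_{u+3b}$ with probability at least $\eta$. If $h(v)\ge h_j$, then $v\in T(s,j)$ already. Otherwise, a geodesic from $v$ to $o$ contains a vertex $v'$ of height $h_j$ with $d_G(v,v')\le k$. Moreover,
$$u+a^{-R}h_j<d(w,v)<u+2b,$$
so (G1) gives $B(v,R)\subset V_{u+3b}\setminus V_u$. Hence $v'\in T(s,j)$, and the event in (4) is independent of $\mathcal F_u$. This gives the stated bound.

Conditioning on $\mathcal F_u$ just sets some edge probabilities to $0$ or $1$. So (1), applied in $V_{u+3b}$, gives
$$\mathbb P\big(K_{u+3b}\cap A\ne\emptyset,\ K_{u+3b}\cap T(s,j)=\emptyset\mid\mathcal F_u\big)\le1-\eta.$$
On $E(s,u+3b,j)$, either this event occurs or $E(u+b,u+2b,j+1)$ occurs. By the induction hypothesis,
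$$\mathbb P\big(E(s,u+3b,j)\mid\mathcal F_u\big)\le1-\eta/2.$$
Apply this successively at $u=s,s+3b,s+6b,\dots$. Since $Mh_j=\lambda b$, there is room for $\lfloor\lambda/3\rfloor$ applications. Now (3) gives (5).

**Conclusion.** Choose $j$ with $t\le h_j<\lambda t$. Take $N\ge j$ and put $m=\lfloor\ell/(Mh_j)\rfloor$. If $\mathcal R_\ell$ occurs and $K_\ell$ misses $\{h\ge t\}$, then $E(iMh_j,(i+1)Mh_j,j)$ occurs for all $0\le i<m$. By (5), this has probability at most $2^{-m}$. Let $N\to\infty$. ∎

This bound is strong enough to control all clusters at once.

**Lemma 3.** *For each $\varepsilon>0$ there is $r$ such that, for all $z\in Z$ and $0<s\le1$, the following holds with probability at least $1-\varepsilon$. Every vertex $v\in D(z,10s)$ whose cluster has $d$-diameter at least $s$ is connected in $D(v,s/2)$ to $B(x(z,s),r)$.*

*Proof.* Take $\beta>0$ with $\sqrt\beta/(1-\sqrt a)<1/2$. For every vertex $w\in D(z,11s)$ with $h(w)<\beta s$, apply Proposition 2 with
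$$\ell_w=\sqrt{s\,h(w)},\qquad t=h(w)/a.$$
By (G2), the probability that any of the exceptional events occurs is at most
$$\sum_{n:\,a^n<\beta s}C'(s/a^n)^Q\exp\big(-ca\sqrt{s/a^n}\big).$$
For small $\beta$, this is at most $\varepsilon$, uniformly in $z$ and $s$.

Suppose that none occurs, and start from $v_0=v$. While $h(v_i)<\beta s$, the cluster leaves $D(v_i,\ell_{v_i})$, because $2\ell_{v_i}<s$. So $v_i$ is connected in that ball to a vertex $v_{i+1}$ of height at least $h(v_i)/a$.

The radii used sum to at most $s\sqrt\beta/(1-\sqrt a)<s/2$. The process therefore stays in $D(v,s/2)\subset D(z,11s)$ and ends at height at least $\beta s$. By (G2), its endpoint is within a graph distance $r(\beta)$ of $x(z,s)$. ∎

For $R\geq r$, let $\mathcal L(x,r,R)$ be the event that any two vertices of $B(x,r)$ that are connected to $V\setminus B(x,R)$ are connected to each other in $B(x,R)$. It depends only on edges in $B(x,R+1)$. By uniqueness, it almost surely holds for all large $R$. Thus, by quasi-transitivity,
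$$\lim_{R\to\infty}\inf_x\mathbb P(\mathcal L(x,r,R))=1. \tag{6}$$

For $z\in Z$ and $0<s<t$, let $\mathcal O(z,s,t)$ be the event that any two vertices of $D(z,s)$ that are connected to $V\setminus D(z,t)$ are connected to each other in $D(z,t)$.

**Lemma 4.** *There is $L$ such that, for all $z\in Z$ and $0<s\le1$, some event $\mathcal U(z,s)\subset\mathcal O(z,s,Ls)$ has probability at least $3/4$ and depends only on edges in the annulus $\{s/L\le d(z,\cdot)<Ls\}$.*

*Consequently, there are $C_1\ge1$ and $\alpha\in(0,1]$ such that*
$$\mathbb P(\mathcal O(z,s,t))\ge1-C_1(s/t)^\alpha\qquad(0<s<t\le1). \tag{7}$$

*Proof.* Put $x=x(z,s)$. Take $r$ from Lemma 3 with $\varepsilon=1/8$. By (6), choose $R$ so that $\mathcal L(x,r,R)$ has probability at least $7/8$. By (G1), there is $L\ge200$, independent of $z$ and $s$, with
$$B(x,R)\subset\{s/L\le d(z,\cdot)<Ls/10\}.$$

A *crossing* is an open path in the annulus from $\{s\le d(z,\cdot)<10s\}$ to $\{d(z,\cdot)\ge Ls/10\}$. Let $\mathcal U(z,s)$ be the event that any two crossings are connected in the annulus. By (G1), an open path from $D(z,s)$ to $V\setminus D(z,Ls)$ contains a crossing before its first exit from $D(z,Ls)$. Hence $\mathcal U(z,s)\subset\mathcal O(z,s,Ls)$.

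On the event of Lemma 3, each crossing is connected in the annulus to $B(x,r)$. Each crossing also has a vertex outside $B(x,R)$. So if $\mathcal L(x,r,R)$ also holds, then $\mathcal U(z,s)$ holds. This gives probability at least $3/4$.

Finally, the events $\mathcal U(z,L^{2i}s)$ with $i\geq 0$ and $L^{2i+1}s\le t$ are independent, and each implies $\mathcal O(z,s,t)$. This proves (7). ∎

## 4. Uniqueness near the boundary

A *$W$-cluster* is a cluster of the subgraph induced on $W\cap V$.

**Proposition 5.** *Let $W\subset\bar V$ be open, and let $J\subset W\cap Z$ be a continuum. For any two points of $J$, almost surely some $W$-cluster accumulates at both.*

*Proof.* We construct a pseudometric measuring the failure of this conclusion, and show that it vanishes on $J$.

**Step 1: the pseudometric.** Every neighbourhood of a boundary point contains arbitrarily large graph balls. Hence the infinite cluster almost surely accumulates at every point of $Z$. In particular, it leaves every ball $D(\xi,t)$ with $t\le t_*:=\operatorname{diam}(Z)/3$.

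Fix $\xi\in W\cap Z$ and $t\le t_*$ with $D(\xi,t)\subset W$. By (7) and monotonicity, almost surely $\mathcal O(\xi,s,t)$ holds for all small $s$. So exactly one $W$-cluster accumulates at $\xi$. Call it $K_\xi$. Moreover, almost surely, for all small $s$,
$$\text{every $W$-cluster that meets }D(\xi,s)\text{ and leaves }D(\xi,t)\text{ equals }K_\xi. \tag{8}$$

Define a pseudometric on $W\cap Z$ by
$$\rho(\xi,\zeta)=\mathbb P(K_\xi\ne K_\zeta).$$
If $d(\xi,\zeta)<s<t$, then $K_\xi=K_\zeta$ almost surely on $\mathcal O(\xi,s,t)$. Thus
$$\rho(\xi,\zeta)\le C_1\big(d(\xi,\zeta)/t\big)^\alpha, \tag{9}$$
so $\rho$ is continuous. Similarly,
$$K_\xi=K_\zeta\ \text{ a.s. on }\mathcal U(\xi,s),\qquad\text{if }d(\xi,\zeta)<s\le t/L. \tag{10}$$

If $p=1$, then $\rho$ is continuous and $\{0,1\}$-valued, so it vanishes on $J$. Assume from now on that $p<1$.

**Step 2: the zero sets of $\rho$ are large.** We claim that if $\xi\in Z$, $0<t\le t_*$ and $D(\xi,2t)\subset W$, then
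$$\text{some }\zeta\in Z\text{ has }d(\xi,\zeta)=t\text{ and }\rho(\xi,\zeta)=0. \tag{11}$$

Suppose not, and let $\Sigma=\{\zeta\in Z:d(\xi,\zeta)=t\}$. For each $\zeta\in\Sigma$, apply (8) at $\xi$ and at $\zeta$ with radius $t/2$. Since $\rho(\xi,\zeta)>0$, there is $s_\zeta<t/2$ such that the decreasing event
$$\{D(\xi,s_\zeta)\not\leftrightarrow D(\zeta,s_\zeta)\text{ in }W\}$$
has positive probability.

Cover the compact set $\Sigma$ by finitely many of the balls $D(\zeta,s_\zeta)$, and call their union $O$. By Harris's inequality, for some $s<t$ the event $\{D(\xi,s)\not\leftrightarrow O\text{ in }W\}$ has positive probability.

Only finitely many edges join $D(\xi,t)\setminus O$ to $V\setminus D(\xi,t)$. Indeed, infinitely many such edges would accumulate at a point of $\Sigma\setminus O$. By Harris's inequality again, with positive probability these edges are all closed as well. Then no open path from $D(\xi,s)$ leaves $D(\xi,t)$. This contradicts the first paragraph of Step 1 and proves (11).

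**Step 3: packing numbers.** Suppose that two points of $J$ have $\rho$-distance $\Delta>0$. Fix $t\le t_*$ such that $W$ contains the $4t$-neighbourhood of $J$. Let $J_u$ be the closed $u$-neighbourhood of $J$ in $Z$. Call a set that is $\epsilon$-separated for $\rho$ an *$\epsilon$-packing*. By (9) and (G3), for $\epsilon\le1$,
$$\text{every $\epsilon$-packing in $J_{2t}$ has at most }C_2\epsilon^{-Q/\alpha}\text{ points}. \tag{12}$$
Fix an integer $m>2\cdot32^{Q/\alpha}$.

*Claim.* There is $C_3$ such that the following holds for all small $\epsilon$. If $F\subset J_t$ is an $\epsilon$-packing with $|F|\ge\Delta/\epsilon$, then there is an $(\epsilon/32)$-packing $F'$ with $|F'|\ge m|F|/2$, all of whose points are within $d$-distance $C_3\epsilon^{1/(4Q)}$ of $F$.

The Claim leads to a contradiction as follows. Take $\epsilon_0$ small and put $\epsilon_n=32^{-n}\epsilon_0$, so that $\sum_n C_3\epsilon_n^{1/(4Q)}\le t$. By the intermediate value theorem, $J$ contains an $\epsilon_0$-packing with at least $\Delta/\epsilon_0$ points. Since $m/2>32$, the Claim can be iterated. It yields $\epsilon_n$-packings in $J_t$ with at least $(m/2)^n$ points. This contradicts (12) for large $n$.

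**Step 4: proof of the Claim.** Put $\delta=\epsilon^{1/(2Q)}$. Call $\xi\in F$ *thick* if $\rho(\xi,\cdot)<\epsilon/4$ throughout $Z\cap D(z,\delta)$ for some $z\in J_{2t}$. Otherwise call it *thin*. The centres $z$ belonging to distinct thick points are $\delta$-separated for $d$. By (G3), there are at most $C\epsilon^{-1/2}$ thick points. For small $\epsilon$, at least half of $F$ is therefore thin.

Fix a thin $\xi$. Put $s=\Lambda\delta$ and $n=\lceil\delta^{-1/2}\rceil$. For small $\epsilon$,
$$2nLs+s\le C_3\delta^{1/2}\le t,\qquad\text{where }C_3=5L\Lambda.$$
By (11), choose $z_1,\dots,z_n\in Z$ with
$$d(\xi,z_i)=2iLs,\qquad\rho(\xi,z_i)=0.$$

Since $\xi$ is thin, $Z\cap D(z_i,\delta)$ contains a point at $\rho$-distance at least $\epsilon/4$ from $\xi$. Lemma 1(a) and continuity then give
$$y_i\in Z\cap D(z_i,s)\quad\text{with}\quad\rho(\xi,y_i)=\epsilon/4.$$
The balls $D(z_i,Ls)$ are disjoint, so the events $\mathcal U_i=\mathcal U(z_i,s)$ are independent. By (10), almost surely on $\mathcal U_i$ we have $K_{y_i}=K_{z_i}=K_\xi$.

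We show that the $y_i$ contain an $(\epsilon/32)$-packing of size $m$. If not, a maximal packing and the pigeonhole principle give an index $j$ and a set $I$ with $|I|\ge n/m$, such that $\rho(y_i,y_j)<\epsilon/32$ for all $i\in I$.

Suppose that $K_\xi\ne K_{y_j}$. Then, for each $i\in I$, either $\mathcal U_i$ fails or $K_{y_i}\ne K_{y_j}$. One of these alternatives occurs for at least half of $I$. Hoeffding's inequality for the first and Markov's inequality for the second give
$$\frac\epsilon4=\mathbb P(K_\xi\ne K_{y_j})\le e^{-|I|/8}+\frac\epsilon{16}.$$
This is false for small $\epsilon$, because $|I|\ge\epsilon^{-1/(4Q)}/m$.

Let $F'$ be the union of these $m$-point packings over all thin $\xi$. Points arising from different $\xi$ have $\rho$-distance at least $\epsilon/2$. So $F'$ has the required properties. ∎

## 5. Percolation on nets of the limit set

An *$\ell$-net* is a maximal $\ell$-separated subset $X$ of $Y$. Declare two of its points adjacent if their distance is at most $2\ell$. By (G3), degrees are bounded by a constant $N_0$ independent of $\ell$.

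For any continuum in $Y$, the net points at distance less than $\ell$ from it span a connected subgraph, since their open $\ell$-balls cover it. In particular, $X$ is connected.

The next proof uses a standard count of embedded binary trees, as in [R].

**Lemma 6.** *For each $\kappa\ge1$ there is $\varepsilon_0>0$ with the following property. Let $X$ be an $\ell$-net, for any $\ell>0$. Suppose its sites are randomly declared good or bad, so that every $\kappa\ell$-separated set $S\subset X$ is entirely bad with probability at most $\varepsilon_0^{|S|}$. Then any $y,y'\in X$ are joined by a path of good sites with probability at least $1/2$.*

*Proof.* Suppose there is no such path. Let $F$ be a minimal set of bad sites meeting every path from $y$ to $y'$. It is nonempty. Put $\sigma(z)=\min\{d(z,y),d(z,y')\}$. We claim that
$$z\in F,\ \ 2\Lambda\ell\le s\le\sigma(z)\quad\Longrightarrow\quad F\cap\{s/(2\Lambda)\le d(z,\cdot)\le2\Lambda s\}\ne\emptyset. \tag{13}$$

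By minimality, some simple path from $y$ to $y'$ meets $F$ only at $z$. It visits $\{s\le d(z,\cdot)\le2s\}$ both before and after $z$. By Lemma 1(b), these two visits can be joined by a net path in the annulus of (13). The rerouted path must meet $F$, and it can do so only in its new part. This proves (13).

Put $b=16\Lambda^2+\kappa$ and $\ell_k=b^k\ell$. A *$0$-tree* rooted at $z\in X$ is the set $\{z\}$. A *$k$-tree* rooted at $z$ is the union of two $(k-1)$-trees, rooted at $z$ and at some $z'\in X$ with
$$\ell_k\le d(z,z')\le4\Lambda^2\ell_k.$$
A $k$-tree lies within distance $8\Lambda^2\ell_k$ of its root. Its two halves are therefore at distance at least $\ell_k-16\Lambda^2\ell_{k-1}\ge\kappa\ell$. So it consists of $2^k$ points and is $\kappa\ell$-separated.

Let $n_k$ be the maximal number of $k$-trees with a given root. By (G3), $n_k\le C_4b^{Qk}n_{k-1}^2$. Since $\sum_k2^{-k}\log(C_4b^{Qk})$ converges, $n_k\le C_5^{2^k}$.

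If $z\in F$ and $\sigma(z)\ge8\Lambda^2\ell_k$, then $F$ contains a $k$-tree rooted at $z$. This follows by induction from (13) with $s=2\Lambda\ell_k$, because the new point $z'$ has $\sigma(z')\ge4\Lambda^2\ell_k\ge8\Lambda^2\ell_{k-1}$.

For $z\in X$, let $k(z)$ be the largest $k\ge1$ with $\sigma(z)\ge8\Lambda^2\ell_k$, or $0$ if there is none. By (G3), at most $C_6b^{Qk}$ sites have $k(z)=k$. We have shown that some $z$ is the root of an entirely bad $k(z)$-tree. This has probability at most
$$\sum_{k\ge0}C_6b^{Qk}(C_5\varepsilon_0)^{2^k}.$$
The constants do not depend on $\ell,X,y,y'$, and the sum is at most $1/2$ for small $\varepsilon_0$. ∎

## 6. Proofs of Proposition C and Theorem A

Let $\ell$ be small and let $X$ be an $\ell$-net of $Y$. All constants below are independent of $\ell$ and $X$.

**Step 1: fix the range of dependence.** For $y\in X$, let $u=x(y,\ell)$. Let $u^-$ be the vertex $k_0$ steps earlier on the same ray, and put
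$$\Omega(y)=\{v\in V:d_G(v,u)\le d_G(v,u^-)\}.$$
We have $v\in\Omega(y)$ exactly when $(v|u)-(v|u^-)\ge k_0/2$. By hyperbolicity, this difference equals
$$\min\{(v|y),|u|\}-\min\{(v|y),|u|-k_0\}+O(1).$$
It is at least $k_0-O(1)$ if $v\in D(y,3\Lambda\ell)$. It is $O(1)$ if $(v|y)\le|u|-k_0$. These error terms do not depend on $k_0$. We can therefore fix $k_0$, and then $\kappa\ge1$, so that
$$V\cap D(y,3\Lambda\ell)\subset\Omega(y)\subset D(y,\kappa\ell/2). \tag{14}$$

**Step 2: choose the remaining constants.** Take $\varepsilon_0$ from Lemma 6 for this $\kappa$, and put $\varepsilon=\varepsilon_0/(4N_0+2)$. Take $r$ from Lemma 3 for $\varepsilon$. By (6), take $R\geq r$ with $\inf_x\mathbb P_p(\mathcal L(x,r,R))\ge1-\varepsilon$. Finally, by (G1), take $\delta\in(0,1/100)$ such that the vertices $x_y=x(y,\delta\ell)$ satisfy
$$B(x_y,R+1)\subset D(y,\ell/2). \tag{15}$$

**Step 3: connect neighbours.** Let $y,y'\in X$ be adjacent, and let $W=D(y,3\Lambda\ell)$. By Lemma 1(a) and Proposition 5, almost surely some $W$-cluster accumulates at both $y$ and $y'$. Its diameter is at least $\ell$.

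Apply Lemma 3 at $y$ and at $y'$ with $s=\delta\ell$. With probability at least $1-2\varepsilon$, this $W$-cluster meets both $B(x_y,r)$ and $B(x_{y'},r)$. By (14),
$$\mathbb P_p\big(B(x_y,r)\leftrightarrow B(x_{y'},r)\text{ in }\Omega(y)\big)\ge1-2\varepsilon.$$

**Step 4: lower the parameter.** The last event is specified by the quadruple $(u^-,u,x_y,x_{y'})$. By (G2), its graph diameter is bounded. So only finitely many quadruples occur up to automorphisms of $G$. Hence there is a single $R'$ for which all the events
$$\mathcal E(y,y')=\{B(x_y,r)\leftrightarrow B(x_{y'},r)\text{ in }\Omega(y)\cap B(u,R')\}$$
have $\mathbb P_p$-probability at least $1-3\varepsilon$.

Up to automorphisms, there are finitely many events $\mathcal E(y,y')$ and $\mathcal L(x_y,r,R)$. Each depends on finitely many edges. By continuity, there is $q\in(0,p)$, independent of $\ell$, such that
$$\mathbb P_q(\mathcal E(y,y'))\ge1-4\varepsilon,\qquad\mathbb P_q(\mathcal L(x_y,r,R))\ge1-2\varepsilon.$$

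**Step 5: renormalize.** Call $y$ good if $\mathcal L(x_y,r,R)$ holds and $\mathcal E(y,y')$ holds for every neighbour $y'$. Under $\mathbb P_q$, a site is bad with probability at most $\varepsilon_0$. By (14) and (15), its state depends only on edges in $D(y,\kappa\ell/2)$. So Lemma 6 applies.

Consider a path $(y_i)$ of good sites. The open paths supplied by $\mathcal E(y_{i-1},y_i)$ and $\mathcal E(y_i,y_{i+1})$ both meet $B(x_{y_i},r)$. By (15), both leave $B(x_{y_i},R)$. The event $\mathcal L(x_{y_i},r,R)$ therefore connects them. Thus, for all small $\ell$,
$$\mathbb P_q\big(B(x_y,r)\leftrightarrow B(x_{y'},r)\big)\ge1/2\qquad\text{for all }y,y'\in X. \tag{16}$$

**Step 6: arbitrary orbit points.** Let $g\in H$ and $n=\lfloor|go|/2\rfloor$. By quasiconvexity, a midpoint of $[o,go]$ is within bounded distance of $Ho$. So some element of $H$ sends $(o,go)$ to a pair $v,v'\in Ho$ with $|v|,|v'|=n+O(1)$.

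Fix a geodesic line with both ends in $Y$. One of its $H$-translates passes within bounded distance of $v$. By thinness of triangles, $v$ is within bounded distance of a ray from $o$ to a point of $Y$. Hence $d(v,Y)=O(a^n)$, and the same holds for $v'$.

For large $n$, take $\ell=a^n/\delta$. By (G2), $v$ and $v'$ are within bounded graph distance of $x_y$ and $x_{y'}$ for some $y,y'\in X$. Intersect the event in (16) with the event that all edges in suitable balls of bounded radius around $x_y$ and $x_{y'}$ are open. Harris's inequality gives
$$\tau_q(o,go)=\tau_q(v,v')\ge c'>0,$$
with $c'$ independent of $g$. For bounded $n$, use $\tau_q(o,go)\ge q^{|go|}$. This proves Proposition C. ∎

**Proof of Theorem A.** Suppose there is a unique infinite cluster at $p_u$. Apply Proposition C with $H=\operatorname{Aut}(G)$ and $Y=Z$. Quasi-transitivity and Harris's inequality give $\inf_{u,v}\tau_q(u,v)>0$ for some $q<p_u$. This contradicts (2).

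Since its boundary is infinite, $G$ is nonamenable, and so $p_c<p_u$ [H]. The number of infinite clusters at $p_u$ is thus neither $0$ nor $1$. It is therefore infinite. ∎

## 7. Proof of Theorem B

We use standard properties of $\ell^2$-Betti numbers from [Lü].

### Part 2

Let $M$ be a compact hyperbolic $3$-manifold with nonempty totally geodesic boundary. Its fundamental group is torsion-free and hyperbolic, and its boundary at infinity is a Sierpiński carpet. Theorem A applies to all its Cayley graphs.

On the other hand, $M$ is aspherical and homotopy equivalent to a finite $2$-complex. Therefore
$$\beta_1^{(2)}(\pi_1M)\ge-\chi(M)=-\chi(\partial M)/2>0.$$

### Part 1

We need two results on hyperbolic groups.

- **Boundaries.** A one-ended hyperbolic group has $1$-inseparable boundary [BM, Sw]. If, in addition, it is not virtually Fuchsian and does not split over a two-ended subgroup, then its boundary has no local cut points [Bo]. The boundary is then $2$-inseparable.
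- **Strong accessibility.** A torsion-free hyperbolic group has a finite hierarchy, obtained by repeatedly decomposing vertex groups as finite graphs of groups with trivial or infinite cyclic edge groups. One-ended groups are decomposed over infinite cyclic edge groups. The terminal groups are elementary, virtually Fuchsian, or one-ended with no splitting over a two-ended subgroup. All groups in the hierarchy are quasiconvex. See [LT, Corollary 2.7], [Hi], and the formulation in [CM, §1.1].

Groups with infinitely many ends have $\beta_1^{(2)}>0$, so $\Gamma$ is one-ended. Fix a Cayley graph, and suppose it has a unique infinite cluster at $p_u$. Call an infinite subgroup $H$ **coherent** if
$$\inf_{g\in H}\tau_q(1,g)>0\quad\text{for some }q<p_u.$$

**Lemma 7.**

*(a) If $H_1,H_2$ are coherent and $H_1\cap H_2$ is infinite, then $\langle H_1,H_2\rangle$ is coherent.*

*(b) If $H_1$ is coherent and $H_1\cap gH_1g^{-1}$ is infinite, then $\langle H_1,g\rangle$ is coherent.*

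*Proof.* We follow the approach of [HP]. Choose $q<p_u$ that works for the given subgroups. By the relative long-range order theorem in [HP, §1.1], each coset $xH_i$ almost surely has infinite intersection with exactly one cluster. Call it $K(xH_i)$. The event that the cluster of $x$ has infinite intersection with $xH_i$ is increasing. Its probability is positive and independent of $x$.

In (a), Harris's inequality shows that $K(H_1)=K(H_2)$ with positive probability. This event is invariant under the infinite group $H_1\cap H_2$, which acts ergodically. It therefore has probability one.

In (b), the same argument gives $K(H_1)=K(gH_1)$ almost surely. Here we also require a fixed path from $1$ to $g$ to be open, and we use invariance under $H_1\cap gH_1g^{-1}$.

Translating these identities shows, in either case, that $x\mapsto K(xH_1)$ is almost surely constant on the generated subgroup. For $x$ in that subgroup, Harris's inequality gives $\tau_q(1,x)\ge\mathbb P_q(1\in K(H_1))^2>0$. ∎

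We now prove, by induction from the bottom of the hierarchy, that each non-elementary group $H$ in it with $\beta_1^{(2)}(H)=0$ is coherent.

Suppose $H$ is terminal. Non-elementary virtually Fuchsian groups have positive first $\ell^2$-Betti number, so $H$ is not one of them. Its limit set is therefore $2$-inseparable, and Proposition C shows that $H$ is coherent.

Otherwise, $H$ is one-ended and is decomposed over infinite cyclic edge groups. All $\ell^2$-Betti numbers of $\mathbb Z$ vanish. The Mayer–Vietoris sequence therefore gives
$$\beta_1^{(2)}(H)=\sum_v\beta_1^{(2)}(H_v).$$
By induction, each vertex group $H_v$ is coherent or infinite cyclic. They cannot all be cyclic. If they were, $H$ would commensurate an infinite cyclic subgroup, and would be elementary.

Start with a coherent vertex group, and add the other vertex groups one at a time along a maximal subtree. Use Lemma 7(a) for a coherent vertex group. Use Lemma 7(b) for a cyclic one, whose generator centralizes the adjacent edge group. Then add the stable letters using Lemma 7(b). After finitely many steps, $H$ is shown to be coherent.

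In particular, $\Gamma$ is coherent, which contradicts (2). So uniqueness fails at $p_u$. Since $p_c<p_u$ [H], there are infinitely many infinite clusters at $p_u$. ∎
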